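# Large cardinals do not imply the existence of a precipitous ideal on ω₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any model of ZFC, a forcing of size less than $\beth_\omega$ produces a model with no precipitous ideal on $\omega_1$. Hence no large cardinal axiom preserved by small forcing implies that such an ideal exists. This answers a question of Jech. We also show, from a huge cardinal, that there is a model of ZFC over which no set forcing yields Woodin's Strong Condensation for $H(\omega_3)$.

## 1. Introduction

Friedman [Fr] sought to isolate the combinatorial content of $V=L$ by axioms centred on condensation. His strongest principle turned out to have only models close to $L$, and he hoped for analogues in the setting of large cardinals. A central test of how much of the combinatorics of $L$ is compatible with large cardinals is the following question of Jech (see [Wu]):

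> Does some large cardinal axiom imply that there is a precipitous ideal on $\omega_1$?

Throughout, ideals are proper, countably complete and contain all singletons. Normality is not assumed. An ideal is *precipitous* if its generic ultrapowers are well-founded.

The best previous results known to me are these.

* Foreman, Magidor and Shelah [FMS] showed that a small forcing makes the nonstationary ideal non-precipitous.
* Woodin [Wo, Chapter 8] introduced Strong Condensation, an abstract form of the condensation lemma. Strong Condensation for $H(\omega_3)$ implies CH and that $\omega_1$ carries no precipitous ideal. Forcing it has been the natural approach to Jech's question. Friedman and Holy [FH] forced weaker condensation principles while preserving very large cardinals.
* Schimmerling and Veličković [SV], using inner models of Neeman, showed that a Woodin limit of Woodin cardinals does not imply that there is a precipitous ideal on $\omega_1$.
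* Wu [Wu] forced Strong Condensation for $H(\omega_2)$. He obtained a model with a supercompact cardinal in which no ideal on $\omega_1$ *definable over $H(\omega_2)$* is precipitous.

We answer the question in full. For $g,h:\omega_1\to\omega_1$, write $g<^*h$ if $g(\beta)<h(\beta)$ for all sufficiently large $\beta$. This relation is well-founded, and its rank function is the Galvin–Hajnal rank [GH].

**Theorem A.** *Assume CH and $2^{\aleph_1}=\aleph_2$. There is a cardinal-preserving forcing of size $\aleph_3$ which forces:*

1. *some $f:\omega_1\to\omega_1$ has $<^*$-rank at least $\omega_3$;*
2. *in every $\omega_3$-sequence of subsets of $\omega_1$, some term is covered by countably many earlier terms;*
3. *there is no precipitous ideal on $\omega_1$.*

Clause (3) follows from the other two. By (2), $\mathcal P(\omega_1)/I$ has the $\aleph_3$-chain condition for every ideal $I$. If $I$ is precipitous and $j$ is its generic embedding, then $\omega_3$ remains a cardinal, so $j(\omega_1)\le\omega_3$. But (1) gives $\omega_3\le[f]<j(\omega_1)$.

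The hypotheses of Theorem A are forced by $\mathrm{Add}(\omega_1,1)*\mathrm{Add}(\omega_2,1)$. By the Lévy–Solovay theorem [LS] and its usual extensions, we obtain:

**Corollary.** *ZFC proves that some forcing of size less than $\beth_\omega$ forces that there is no precipitous ideal on $\omega_1$. In particular, supercompact, extendible and huge cardinals, if consistent, do not imply that there is one.*

CH fails in the model of Theorem A. Our second theorem shows that a forcing which works over every model cannot avoid this. It also shows that Wu's forcing theorem does not extend to $H(\omega_3)$.

**Theorem B.** *If ZFC with a huge cardinal is consistent, then so is ZFC together with the statement "every set-generic extension satisfying CH has a precipitous ideal on $\omega_1$". Over a model of this theory, no set forcing yields Strong Condensation for $H(\omega_3)$.*

Theorem A is proved in three steps.

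* Section 2 adds a variant of Velleman's simplified morass with linear limits [Ve], in which infinitely many copies may be amalgamated at once.
* Section 3 adds a system of countable models, in the style of Todorčević's matrices [To] and the symmetric systems of Asperó and Mota [AM].
* Section 4 adds functions below a fixed $f$, indexed by a well-founded relation of rank $\omega_3$. The relation is chosen so that an isomorphism-of-names argument proves (2), in Section 5.

Section 6 proves Theorem B and is independent of the rest.

## 2. A morass with infinite splitting

Assume CH and $2^{\aleph_1}=\aleph_2$.

A *system* is a $\subseteq$-directed family $\mathcal S\subseteq[\omega_3]^{\le\aleph_1}$ with $\emptyset\in\mathcal S$, in which each member $Y$ is given a *level* $\mathrm{lv}(Y)<\omega_2$ and a *presentation* $\langle Y(i):i<\ell(Y)\rangle$, where $\ell(Y)\le\omega_1$. Writing $\mathcal S{\restriction}Y=\{X\in\mathcal S:X\subseteq Y\}$, we require the following.

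**(S1)** $\mathrm{lv}(\emptyset)=0$ and $|\mathcal S{\restriction}Y|\le\aleph_1$. If $X\subsetneq Y$, then $\mathrm{lv}(X)<\mathrm{lv}(Y)$, and every ordinal in between is the level of a member $X'$ with $X\subseteq X'\subseteq Y$.

**(S2)** If $\mathrm{lv}(X)=\mathrm{lv}(Y)$, then $X\cap Y$ is an initial segment of both sets. Moreover there is an order isomorphism $X\to Y$, and it carries $\mathcal S{\restriction}X$ onto $\mathcal S{\restriction}Y$, preserving levels and presentations.

**(S3)** Each $Y(i)$ is a member properly contained in $Y$, and each member properly contained in $Y$ is contained in some $Y(i)$. If $\mathrm{lv}(Y)$ is zero or a successor, then $\ell(Y)<\omega_1$. If $\mathrm{lv}(Y)$ is a limit, then $\ell(Y)$ is a limit and the presentation is strictly increasing with union $Y$. In that case, for each limit $i<\ell(Y)$, the set $Y(i)$ has limit level and presentation $\langle Y(k):k<i\rangle$.

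Let $\mathbb T$ consist of the systems $p$ with a largest member $\mathrm{top}(p)$. Put $q\le p$ if $p=q{\restriction}\mathrm{top}(p)$, including levels and presentations. We extend conditions in three ways.

*Successors.* Add any set of size at most $\aleph_1$ properly containing $\mathrm{top}(p)$, at the next level, with presentation $\langle\mathrm{top}(p)\rangle$.

*Limits.* Let $\langle p_i:i<\gamma\rangle$ be strictly decreasing, where $\gamma\le\omega_1$ is a limit, and suppose the present operation was used at all smaller limits. Add $\bigcup_i\mathrm{top}(p_i)$ to $\bigcup_i p_i$, at the supremum of the levels, with presentation $\langle\mathrm{top}(p_i):i<\gamma\rangle$.

*Amalgamations.* Let $0<\varepsilon<\omega_1$. Let $p_k$, for $k\le\varepsilon$, be isomorphic conditions with tops $Y_k=R\cup T_k$, where the $T_k$ are nonempty and $R<T_k<T_l$ for $k<l$. Add $\bigcup_kY_k$ to $\bigcup_kp_k$, at the next level, with presentation $\langle Y_k:k\le\varepsilon\rangle$.

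To check the last operation, let $k\ne l$. A member of $p_k$ contained in $Y_l$ is a subset of $R$, so it belongs to $p_l$ with the same level and presentation. If $X\in p_k$ and $X'\in p_l$ have the same level, and $\pi:Y_k\to Y_l$ is the isomorphism, then $X\cap X'=\pi[X]\cap X'\cap R$. This is an initial segment of $X'$, and symmetrically of $X$. The other requirements are immediate.

**Lemma 1.** *$\mathbb T$ has size $\aleph_3$, adds no $\omega_1$-sequences of ordinals, and is $\aleph_3$-cc. The union $\mathcal F$ of a generic filter is a system with the following properties.*

**(F1)** *$\mathcal F$ is cofinal in $[\omega_3]^{\le\aleph_1}$ and has members of every level below $\omega_2$.*

**(F2)** *For every $g:\mathcal F\to\mathcal F$ there is $Y\in\mathcal F$ with $\ell(Y)=\omega_1$ and $g(Y(i))\subseteq Y(i+1)$ for all $i$.*

**(F3)** *Suppose $I\subseteq\omega_3$ is unbounded, $i\in B_i\in\mathcal F$ for $i\in I$, and $0<\varepsilon<\omega_1$. Then there are an increasing sequence $\langle i_k:k\le\varepsilon\rangle$ in $I$ and a set $Z\in\mathcal F$ which is the top of an amalgamation, with presentation $\langle Y_k:k\le\varepsilon\rangle$, such that $B_{i_k}\subseteq Y_k$ and the isomorphism $Y_\varepsilon\to Y_k$ maps $B_{i_\varepsilon}$ onto $B_{i_k}$.*

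*Proof.* Using the limit operation, we can build a decreasing sequence of length $\omega_1+1$ with arbitrary strict extensions at successor steps. This gives distributivity. It also gives (F2): let $p_{i+1}$ decide $\dot g(\mathrm{top}(p_i))$ and cover it.

The successor operation gives cofinality. So $\mathcal F$ contains increasing chains of every length below $\omega_2$, and (F1) follows.

There are $\aleph_2$ isomorphism types of conditions, and $\aleph_2^{\aleph_1}=\aleph_2$. By the $\Delta$-system lemma, among any $\aleph_3$ distinct conditions there are $\varepsilon+1$ that can be amalgamated. This gives the chain condition.

For (F3), work below a given condition. For each $\zeta<\omega_3$ choose $p_\zeta$ deciding an element $i\ge\zeta$ of $\dot I$ and the set $\dot B_i$, with $B_i\in p_\zeta$. Amalgamate as before, including the positions of $i$ and $B_i$ in the isomorphism type. ∎

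Call the extension $V_1$. Every member of $\mathcal F$ is contained in members of all higher levels.

**Lemma 2.** *If $\mathrm{lv}(X)\le\mathrm{lv}(Y)$, there is $X'\in\mathcal F$ with $X\cap Y\subseteq X'\subseteq Y$ and $\mathrm{lv}(X')=\mathrm{lv}(X)$. Consequently, all $\subseteq$-minimal members of $\mathcal F$ containing a given set have the same level.*

*Proof.* Take $Y'\supseteq X$ of the same level as $Y$. The isomorphism $Y'\to Y$ fixes $Y'\cap Y$ pointwise. Let $X'$ be the image of $X$. ∎

For $\eta<\xi<\omega_3$, the least level of a member containing both is a successor. Call it $\rho(\eta,\xi)+1$. By Lemma 2, the restriction of $\rho$ to $Y$ can be computed in $\mathcal F{\restriction}Y$. Put
$$D_\nu(\xi)=\{\eta<\xi:\rho(\eta,\xi)<\nu\}.$$
By (S2),
$$\xi\in X\ \Rightarrow\ D_{\mathrm{lv}(X)}(\xi)=X\cap\xi,\qquad\quad \eta\in D_\nu(\xi)\ \Rightarrow\ D_\nu(\eta)=D_\nu(\xi)\cap\eta. \tag{1}$$

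Our functions will be indexed by $Q=\omega_3\times\omega_2$, with the relation
$$(\eta,\nu')\prec(\xi,\nu)\iff \eta<\xi,\quad \nu\le\nu',\quad \rho(\eta,\xi)\le\nu'.$$
The point $(\xi,\nu)$ has $\prec$-rank exactly $\xi$.

## 3. Countable pieces of the morass

### 3.1. A system of countable models

Let $\theta_\mu$ be the order type of the members of level $\mu$. For such a member $Y$, let $\pi_Y:\theta_\mu\to Y$ be the increasing enumeration. Let $\mathfrak M_\mu$ be the pullback of the system $\mathcal F{\restriction}Y$ to $\theta_\mu$; it does not depend on $Y$. Fix
$$H=H(\omega_2)^{V_1},\qquad\mathfrak A=(H,\in,\lhd,\langle\mathfrak M_\mu:\mu<\omega_2\rangle),$$
where $\lhd$ is a well-order of $H$. For nonempty $a\in H$, let $e_a$ be the $\lhd$-least surjection $\omega_1\to a$.

The *height* of a countable elementary submodel $M$ of $\mathfrak A$ is $\mathrm{ht}(M)=M\cap\omega_1$. For nonempty $a\in M$ we have
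$$M\cap a=e_a[\mathrm{ht}(M)]. \tag{2}$$
So if $M$ and $M'$ have the same height, their common ordinals form an initial segment of the ordinals of each. An isomorphism $M\to M'$ fixes these ordinals.

In $V_1$, let $\mathbb L$ consist of the countable sets $p$ of countable elementary submodels of $\mathfrak A$ such that:

**(L1)** members of the same height are isomorphic;

**(L2)** if $M,M'\in p$ and $\mathrm{ht}(M)<\mathrm{ht}(M')$, then $M$ is an element of some member of $p$ of height $\mathrm{ht}(M')$.

Order $\mathbb L$ by reverse inclusion. It is $\sigma$-closed and has size $\aleph_2$. If two conditions realize the same set of isomorphism types, their union is a condition. So $\mathbb L$ is $\aleph_2$-cc, by CH.

Let $V_2$ be the extension and let $\mathcal N$ be the union of the generic filter. Then $\mathcal N$ satisfies (L1) and (L2). It covers $H$, because $p\cup\{M\}$ is a condition whenever $p\in M$.

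In $V_2$ we still have CH, $2^{\aleph_1}=\aleph_2$ and (F1). We also have (F3), since $|\mathbb L|=\aleph_2$ implies that any family as in (F3) has an unbounded subfamily in $V_1$. **We work in $V_2$ until the end of Section 5.**

### 3.2. Intersections

A *chart* is a pair $(Y,M)\in\mathcal F\times\mathcal N$ with $\mathrm{lv}(Y)\in M$. Put
$$Y^M=\pi_Y[M\cap\theta_{\mathrm{lv}(Y)}],\qquad \mathcal F(Y,M)=\{X\in\mathcal F{\restriction}Y:\pi_Y^{-1}[X]\in M\}.$$
By (2), these depend only on $Y$ and $\mathrm{ht}(M)$, and they increase with the height. Elementarity gives the following facts.

* If $X\in\mathcal F(Y,M)$, then $(X,M)$ is a chart, $X^M=X\cap Y^M$ and $\ell(X)\in M$. Also $X(i)\in\mathcal F(Y,M)$ for $i<\min(\ell(X),\mathrm{ht}(M))$.
* If $(X,M)$ is a chart and $\ell(X)=\omega_1$, then $X^M=\bigcup_{i<\mathrm{ht}(M)}X(i)^M$.
* If $\eta<\xi$ are in $Y^M$, then $\rho(\eta,\xi)\in M\cap\mathrm{lv}(Y)$.
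* If $\xi\in Y^M$, $\nu\in M$ and $\nu\le\mathrm{lv}(Y)$, then $\mathrm{otp}\,D_\nu(\xi)\in M$.

We use the following construction twice. Let $(Y,M)$ be a chart of height $\varepsilon$, and let $T\subseteq Y^M$. Choose $X\in\mathcal F(Y,M)$ of least level containing $T$, and put
$$\widehat X=\begin{cases}X&\text{if }\ell(X)<\omega_1,\\ X(\varepsilon)&\text{if }\ell(X)=\omega_1.\end{cases} \tag{3}$$
Then $T\subseteq X^M\subseteq\widehat X$. Every term of the presentation of $\widehat X$ is in $\mathcal F(Y,M)$, so none of them contains $T$. Hence $\widehat X$ is minimal among *all* members of $\mathcal F$ containing $T$. Note that $\ell(\widehat X)<\varepsilon$ in the first case and $\ell(\widehat X)=\varepsilon$ in the second.

**Lemma 3.** *Let $(Y,M)$ and $(Y',M')$ be charts of the same height $\varepsilon$, and let $T=Y^M\cap Y'^{M'}$. There are $X\in\mathcal F(Y,M)$ and $X'\in\mathcal F(Y',M')$ such that:*

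(a) *$T$ is an initial segment of both $X^M$ and $X'^{M'}$;*

(b) *if $(X,P)$ and $(X',P')$ are charts of a common height at most $\varepsilon$, then $T\cap X^P=T\cap X'^{P'}$.*

*Proof.* Apply (3) on both sides. By Lemma 2, $\widehat X$ and $\widehat X'$ have the same level. So their presentations have the same length, and the same case of (3) occurs on both sides.

Let $\pi:\widehat X\to\widehat X'$ be the isomorphism. For $P,P'$ as in (b), we have $\pi[X^P]=X'^{P'}$. In the first case this is immediate from (2). In the second it holds because $\pi$ maps $X(i)$ to $X'(i)$, a set of the same level, for every $i<\varepsilon$.

The map $\pi$ fixes the common initial segment $J=\widehat X\cap\widehat X'$, so $X^P\cap J=X'^{P'}\cap J$. As $T\subseteq J$, this gives (b). Taking $P=M$ and $P'=M'$ gives $T=X^M\cap J=X'^{M'}\cap J$, which is (a). ∎

Enumerate the heights occurring in $\mathcal N$ increasingly. For $\beta<\omega_1$, let $\varepsilon_\beta$ be the height with index $\beta+1$, so $\varepsilon_\beta>\beta$. Let $\mathcal N_\beta$ be the set of models in $\mathcal N$ of height $\varepsilon_\beta$. Let $\overline M_\beta$ be their common transitive collapse, and let $o_\beta=\overline M_\beta\cap\mathrm{Ord}$. This is a countable, additively indecomposable ordinal.

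An ordinal $\tau<\omega_2$ is *alive at $\beta$* if it belongs to some $M\in\mathcal N_\beta$. By (L2), the set of such $\beta$ is a nonempty final segment of $\omega_1$. Define
$$c_\tau(\beta)=\begin{cases}o_\beta\cdot\mathrm{otp}(M\cap\tau)&\text{if }\tau\in M\in\mathcal N_\beta,\\0&\text{if $\tau$ is not alive at $\beta$.}\end{cases}$$

A set $Y\in\mathcal F$ is *alive at $\beta$* if its level is. In that case choose $M\in\mathcal N_\beta$ containing $\mathrm{lv}(Y)$, and put
$$Y[\beta]=Y^M,\qquad K(Y,\beta)=Y^M\times(M\cap\mathrm{lv}(Y))\subseteq Q.$$
None of these definitions depends on the choice of $M$. The countable sets $K(Y,\beta)$ increase with $\beta$, and their union is $Y\times\mathrm{lv}(Y)$.

Let $k_Y^\beta$ be the product of the increasing enumerations of the two factors of $K(Y,\beta)$. Its domain is a product of two ordinals below $o_\beta$.

**Lemma 4.** *Let $Y,Y'$ be alive at $\beta$. Then the pullback of $\prec$ under $k_Y^\beta$, and the partial map $(k_{Y'}^\beta)^{-1}\circ k_Y^\beta$, both belong to $\overline M_\beta$.*

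*Proof.* The first is the collapse of a relation definable from $\mathrm{lv}(Y)$. The second is a product of two maps. On first coordinates, by Lemma 3(a), it is the order isomorphism between initial segments of two sets of ordinals in $\overline M_\beta$. On second coordinates, by (2), it is the identity on an ordinal. ∎

### 3.3. Good models

Fix a large regular $\chi$. Let $N$ be a countable elementary submodel of $H(\chi)$ containing $\mathfrak A$, $\mathcal N$ and the system $\mathcal F$, and put $\alpha=N\cap\omega_1$. Call $N$ *good* if:

* $N\cap H\in\mathcal N$;
* there is $Y_N\in\mathcal F$ of limit level, with $\ell(Y_N)=\alpha$, whose presentation is a cofinal chain in $\mathcal F\cap N$.

For such $N$ we have $N\cap\omega_3\subseteq Y_N$ and $\mathrm{lv}(Y_N)=\sup(N\cap\omega_2)$. Also $\sup_{\beta<\alpha}\varepsilon_\beta=\alpha$, and $\overline M_\beta\subseteq N$ for $\beta<\alpha$.

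**Lemma 5.** *Every element of $H(\chi)$ belongs to a good model.*

*Proof.* Work in $V_1$, with $p\in\mathbb L$ and a name $\dot x\in H(\chi)$. Take Skolem hulls in $H(\chi)$ with constants for $p,\dot x,\mathbb L,\mathfrak A$ and the system $\mathcal F$. Choose $g(X)\in\mathcal F$ containing $\omega_3\cap\mathrm{Hull}(\omega_1\cup(\mathcal F{\restriction}X))$, and take $Y$ as in (F2).

For some limit $\alpha<\omega_1$, the model $N_0=\mathrm{Hull}(\alpha\cup\{Y(i):i<\alpha\})$ has $N_0\cap\omega_1=\alpha$. By the choice of $g$, the sets $Y(i)$ for $i<\alpha$ are cofinal in $\mathcal F\cap N_0$.

Take the union of an $N_0$-generic decreasing sequence below $p$, and add the model $N_0\cap H$. The resulting condition forces that $N_0[\dot G]\cap V_1=N_0$. Hence it forces that $N_0[\dot G]$ is good, with witness $Y(\alpha)$. ∎

In the next two lemmas, $N$ is good and $\alpha=N\cap\omega_1$.

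**Lemma 6.** *Let $\beta\ge\alpha$ and $\tau_N=\mathrm{lv}(Y_N)$. Then $Y_N$ is alive at $\beta$. For all $Y\in\mathcal F\cap N$ and $\tau\in N\cap\omega_2$, we have $K(Y,\beta)\subseteq K(Y_N,\beta)$ and $c_\tau(\beta)\le c_{\tau_N}(\beta)$.*

*Proof.* Since $\varepsilon_\beta>\alpha$, there is $M\in\mathcal N_\beta$ with $N\cap H\in M$. Then $N\cap H\subseteq M$ and $\tau_N\in M$. Choose $i<\alpha$ with $Y\subseteq Y_N(i)$. We have $Y_N(i)\in\mathcal F(Y_N,M)$ and $\pi_{Y_N(i)}^{-1}[Y]\in N\cap H$. So $Y\in\mathcal F(Y_N,M)$, and the assertions follow. ∎

**Lemma 7.** *Let $Y\in\mathcal F$ and $\tau<\omega_2$ be arbitrary.*

(a) *There are $Y_0,Y_1\in\mathcal F\cap N$ such that, whenever $Y$ is alive at $\beta<\alpha$, some $Y_m$ is alive at $\beta$ and satisfies $K(Y,\beta)\cap N\subseteq K(Y_m,\beta)$.*

(b) *There are $\tau_0,\tau_1\in N\cap\omega_2$ with $c_\tau(\beta)\le\max(c_{\tau_0}(\beta),c_{\tau_1}(\beta))$ for all $\beta<\alpha$.*

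*Proof.* (a) We may assume that $Y\neq\emptyset$ and that $Y$ first becomes alive at some $\beta_1<\alpha$. Let $\mu=\mathrm{lv}(Y)$. Choose $M\in\mathcal N$ of height $\alpha$ containing $\mu$, and let $\Psi:M\to N\cap H$ be the isomorphism. Put $T=Y^M\cap N$.

*Step 1: $T$ is contained in a member of $\mathcal F\cap N$.* Otherwise $Y_N$ is a minimal member containing $T$. Form $X$ and $\widehat X$ from $(Y,M)$ and $T$ as in (3). By Lemma 2, $\widehat X$ and $Y_N$ have the same level. Thus $\ell(\widehat X)=\alpha$, so $\widehat X=X(\alpha)$, and $\mathrm{lv}(X(i))=\mathrm{lv}(Y_N(i))$ for $i<\alpha$. These ordinals lie in $M\cap N$, so $\Psi$ fixes them. They are cofinal in $N\cap\omega_2$, yet they all lie below $\Psi(\mathrm{lv}(X))\in N\cap\omega_2$. This is a contradiction.

*Step 2: large $\beta<\alpha$.* By Step 1, $T=Y^M\cap Y'^{\,N\cap H}$ for some $Y'\in\mathcal F\cap N$. Take $X,X'$ from Lemma 3; then $X'\in N$. Choose $Y_0\in\mathcal F\cap N$ containing $X'$, of level greater than $\Psi(\mu)$.

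By (2), there is $\beta_0\in[\beta_1,\alpha)$ such that for every $\beta\in[\beta_0,\alpha)$ there are charts $(Y,P)$ and $(Y_0,P')$ of height $\varepsilon_\beta$ with
$$X\in\mathcal F(Y,P),\qquad X'\in\mathcal F(Y_0,P'),\qquad\Psi(\mu)\in P'.$$
For these $\beta$,
$$Y[\beta]\cap N\subseteq T\cap X^P=T\cap X'^{P'}\subseteq Y_0[\beta].$$
If $\nu\in P\cap\mu\cap N$, write $\nu=e_\mu(i)$ with $i<\varepsilon_\beta$. Then $\nu=\Psi(\nu)=e_{\Psi(\mu)}(i)\in P'\cap\mathrm{lv}(Y_0)$. So $Y_0$ works on $[\beta_0,\alpha)$.

*Step 3: the remaining $\beta$.* For $\beta_1\le\beta\le\beta_0$ we have $K(Y,\beta)\cap N=K(Y,\beta)\cap K(Y_0,\beta_0)$. The preimage of $K(Y,\beta)$ under $k_Y^{\beta_0}$ is $\bar e[\varepsilon_\beta]\times\bar e'[\varepsilon_\beta]$, where $\bar e,\bar e'\in\overline M_{\beta_0}$ are the collapses of $e_{\theta_\mu}$ and $e_\mu$. By Lemma 4, applied to $Y$ and $Y_0$ at $\beta_0$, the sequence
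$$\langle K(Y,\beta)\cap N:\beta_1\le\beta\le\beta_0\rangle$$
is therefore definable from elements of $N$. By elementarity, some $Y_1\in\mathcal F\cap N$ is alive at $\beta_1$ and has $K(Y_1,\beta)$ containing the $\beta$th term for each such $\beta$, since $Y$ has this property.

(b) We may assume that $\tau>0$ and that $\tau$ first becomes alive at some $\beta_1<\alpha$. Choose $M\ni\tau$ and $\Psi$ as above, and put $\tau_0=\Psi(\tau)$. For $\beta<\alpha$, the sets $e_\tau[\varepsilon_\beta]$ and $e_{\tau_0}[\varepsilon_\beta]$ have the same order type. So $c_\tau$ and $c_{\tau_0}$ agree on some interval $[\beta_0,\alpha)$ with $\beta_0<\alpha$. Moreover $c_\tau{\restriction}\beta_0$ is definable from $\tau_0,\beta_0,\beta_1$, so it is in $N$. By elementarity it equals $c_{\tau_1}{\restriction}\beta_0$ for some $\tau_1\in N$. ∎

## 4. The main forcing

Put $f(\beta)=o_\beta\cdot o_\beta$. This ordinal is additively indecomposable and exceeds every $c_\tau(\beta)$.

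Consider pairs $(s,\mathcal K)$ of the following kind:

* $s$, the *working part*, is a finite partial function from $Q$ to $f(\beta)$;
* $\mathcal K$ is a finite set of pairs $(Y,\lambda)$, with $Y\in\mathcal F$ alive at $\beta$ and $\lambda<f(\beta)$.

A *solution* of $(s,\mathcal K)$ is a function $u:Q\to f(\beta)$ extending $s$, with range bounded in $f(\beta)$, such that for every $(Y,\lambda)\in\mathcal K$ and all $x,y\in K(Y,\beta)$,
$$u(x)\ge\lambda,\qquad\quad y\prec x\ \Rightarrow\ u(y)<u(x).$$

A *$\beta$-column* is such a pair that has a solution. Its *support* is the union of $\mathrm{dom}(s)$ and the sets $K(Y,\beta)$ for $(Y,\lambda)\in\mathcal K$. The support is countable, and only the values of $u$ on it matter.

**If $s=\emptyset$, a solution always exists.** Let $E$ be the union of the finitely many sets $Y[\beta]$ involved, and let $\lambda$ be the largest lower bound. Then $\mathrm{otp}(E)<o_\beta$, and a solution is given by
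$$v(\xi,\nu)=\lambda+\mathrm{otp}(E\cap\xi)<\lambda+o_\beta. \tag{4}$$

For finite $\Gamma\subseteq\mathcal F\times\omega_2$, define the column
$$\Gamma(\beta)=\bigl(\emptyset,\ \{(Y,c_\tau(\beta)):(Y,\tau)\in\Gamma,\ Y\text{ alive at }\beta\}\bigr).$$

A *condition* in $\mathbb P$ is a sequence $p=\langle p(\beta):\beta<\omega_1\rangle$, with $p(\beta)$ a $\beta$-column, such that for some finite $\Gamma$ we have $p(\beta)=\Gamma(\beta)$ for all but finitely many $\beta$. Put $q\le p$ if both components of $q(\beta)$ contain those of $p(\beta)$, for every $\beta$. The forcing has size $\aleph_3$.

Two conditions are compatible exactly when their columns have a common solution at every $\beta$. By (4), this needs checking only where one of them has a nonempty working part.

Let $p+\Gamma$ be the extension of $p$ obtained by adding the pairs of $\Gamma(\beta)$ at every $\beta$ where $p$ has empty working part.

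**Lemma 8.** *$\mathbb P$ is $\aleph_2$-cc.*

*Proof.* Given $\aleph_2$ conditions, we may assume that their nonempty working parts occur on the same finite set $F\subseteq\omega_1$. To each condition associate the union of its supports at the $\beta\in F$. Regard this as a countable structure recording $\prec$, the working parts, the sets $K(Y,\beta)$ and their lower bounds.

By CH and the $\Delta$-system lemma, two of these structures are isomorphic by a map fixing their intersection. At each $\beta\in F$, a solution on the first structure and its copy on the second combine to give a common solution. ∎

**Lemma 9.** *$\mathbb P$ preserves $\omega_1$.*

*Proof.* Let $N$ be good, let $\alpha=N\cap\omega_1$, and let $p\in\mathbb P\cap N$. By Lemma 5, it suffices to show that $p^*=p+\{(Y_N,\tau_N)\}$ is $(N,\mathbb P)$-generic. Given $q\le p^*$, we find $q'\in\mathbb P\cap N$ such that every $r\le q'$ in $N$ is compatible with $q$.

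Fix $\Gamma$ and a finite set $F$ with $q(\beta)=\Gamma(\beta)$ for $\beta\notin F$. Observe that
$$c_\tau(\beta)+o_\beta=\max(c_{\tau+1}(\beta),c_1(\beta)).$$
Apply Lemma 7(a) to each set in $\Gamma$. Apply Lemma 7(b) to $1$, and to $\tau+1$ for each ordinal $\tau$ in $\Gamma$. Let $\Gamma'\in N$ consist of all pairs formed from the resulting sets and ordinals. Then:

$(*)$ If $\beta<\alpha$, and $\lambda$ is the largest lower bound in $\Gamma(\beta)$, then every solution of $\Gamma'(\beta)$ is $\prec$-increasing and at least $\lambda+o_\beta$ on $K(Y,\beta)\cap N$, for each $Y$ occurring in $\Gamma(\beta)$.

Put $q'(\beta)=\Gamma'(\beta)$ for $\beta\notin F\cap\alpha$.

Now let $\beta\in F\cap\alpha$, and write $q(\beta)=(s,\{(Y_j,\lambda_j):j<n\})$. Combine the maps $k_{Y_j}^\beta$ and a finite listing of $\mathrm{dom}(s)$ into one map $k$, from the disjoint union of their domains onto the support. The *pattern* of the column consists of:

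* these domains, and the relation $k(a)=k(b)$ on their disjoint union;
* the pullbacks of $\prec$ under the maps $k_{Y_j}^\beta$;
* the ordinals $\lambda_j$ and the listed values of $s$.

By Lemma 4, the pattern belongs to $N$.

The restriction of $k$ to $k^{-1}[N]$ also belongs to $N$. Indeed, Lemma 7(a) gives $Y'\in N$ with $K(Y_j,\beta)\cap N=K(Y_j,\beta)\cap K(Y',\beta)$. The relevant restriction of $k_{Y_j}^\beta$ is then $k_{Y'}^\beta\circ\bigl((k_{Y'}^\beta)^{-1}\circ k_{Y_j}^\beta\bigr)$, and Lemma 4 applies.

By elementarity, there is a $\beta$-column $q'(\beta)\in N$ with the same pattern whose map $k'$ extends $k{\restriction}k^{-1}[N]$. Put $\varphi_\beta=k'\circ k^{-1}$. This maps the support of $q(\beta)$ into $N$, and it fixes the points already in $N$. If $u$ solves $q'(\beta)$, then $u\circ\varphi_\beta$ meets the requirements of $q(\beta)$.

This defines $q'\in\mathbb P\cap N$. Let $r\le q'$ be in $N$. We find a common solution of $q(\beta)$ and $r(\beta)$ for every $\beta$.

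*Case 1: $\beta\ge\alpha$.* Here $r(\beta)$ has empty working part, and its pairs have the form $(Y,c_\tau(\beta))$ with $Y,\tau\in N$. The column $q(\beta)$ contains $(Y_N,c_{\tau_N}(\beta))$. By Lemma 6, every solution of $q(\beta)$ solves $r(\beta)$.

In the remaining cases $\beta<\alpha$, so the support of $r(\beta)$ is contained in $N$. Fix a solution $u$ of $r(\beta)$. We change it only outside $N$.

*Case 2: $\beta\in F\cap\alpha$.* Replace $u$ by $u\circ\varphi_\beta$ on the support of $q(\beta)$.

*Case 3: $\beta\in\alpha\setminus F$.* Call $(\xi,\nu)\in Q$

* *low* if $\nu\notin N$;
* *middle* if $\nu\in N$ and $\xi\in N$;
* *high* if $\nu\in N$ and $\xi\notin N$.

Suppose $y=(\eta,\nu')\prec x=(\xi,\nu)$, with both points in some $K(Y,\beta)$. We claim that the class of $y$ is no higher than the class of $x$. This is trivial if $y$ is low, so assume $\nu'\in N$. Let $(Y,M)$ be a chart of height $\varepsilon_\beta<\alpha$.

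By (2), $M\cap(\nu'+1)\subseteq N$. So $\nu\in N$, and $x$ is not low. Suppose $x$ is middle. Then $D_{\nu'+1}(\xi)\in N$. By (1), the position of $\eta$ in this set is $\mathrm{otp}\,D_{\nu'+1}(\eta)$. That ordinal belongs to $M\cap\theta_{\nu'+1}$, which is contained in $N$ by (2). So $\eta\in N$, and $y$ is middle. This proves the claim.

Let $v$ be the solution (4) of $q(\beta)$, and let $\sigma<f(\beta)$ exceed all values of $u$. Use $v$ on low points, $u$ on middle points and $\sigma+v$ on high points. By the claim and $(*)$, this function solves $q(\beta)$. It still solves $r(\beta)$. ∎

Thus $\mathbb P$ preserves all cardinals.

Any column can be extended by adding one value of one of its solutions to its working part. So the generic working parts define total functions $h_x:\omega_1\to\omega_1$, for $x\in Q$, with $h_x(\beta)<f(\beta)$ everywhere.

If $y\prec x$, choose $Y\in\mathcal F$ with $x,y\in Y\times\mathrm{lv}(Y)$. Then $x,y\in K(Y,\beta)$ for all large $\beta$, so every condition of the form $p+\{(Y,0)\}$ forces $h_y<^*h_x$. Such conditions are dense. Hence $h_{(\xi,\nu)}$ has $<^*$-rank at least $\xi$, and $f$ has rank at least $\omega_3$. This proves Theorem A(1).

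## 5. The covering property

Let $p_0\in\mathbb P$, and let $\dot X_i$, for $i<\omega_3$, be names for subsets of $\omega_1$. We find an extension of $p_0$ forcing that some $\dot X_i$ is covered by countably many earlier terms.

For $\gamma<\omega_1$, let $A_{i,\gamma}$ be a maximal antichain among the conditions forcing $\gamma\in\dot X_i$. By Lemma 8 and (F1), there is $B_i\in\mathcal F$ such that:

* $i\in B_i$;
* $B_i$ contains every member of $\mathcal F$ occurring in a condition of $\bigcup_\gamma A_{i,\gamma}$;
* $B_i\times\mathrm{lv}(B_i)$ contains the domains of all working parts of these conditions.

An isomorphism $\pi$ between members of $\mathcal F$ of the same level acts on points of $Q$ through their first coordinates. It preserves $\prec$, and it maps $K(Y,\beta)$ onto $K(\pi[Y],\beta)$ for each member $Y$ contained in its domain. So it carries conditions living on its domain to conditions.

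Pulling $\langle A_{i,\gamma}:\gamma<\omega_1\rangle$ back by $\pi_{B_i}$ gives an element of $H(\omega_2)$. As $2^{\aleph_1}=\aleph_2$, there is an unbounded $I\subseteq\omega_3$ on which this pullback and $\mathrm{lv}(B_i)$ are constant.

Choose an infinite $\varepsilon<\omega_1$ exceeding $\varepsilon_\beta$ for every $\beta$ at which $p_0$ has nonempty working part. Apply (F3) to obtain $Z$, the sets $Y_k=R\cup T_k$ and the indices $i_k$, for $k\le\varepsilon$. Let $\nu^*$ be the common level of the $Y_k$, so $\mathrm{lv}(Z)=\nu^*+1$. The isomorphism $\pi_k:Y_\varepsilon\to Y_k$ carries $A_{i_\varepsilon,\gamma}$ onto $A_{i_k,\gamma}$. By (1),
$$\rho(\eta,\xi)=\nu^*\quad\text{whenever }\eta\in T_k,\ \xi\in T_l,\ k<l. \tag{5}$$

Put $p_1=p_0+\{(Z,0)\}$. Any model containing $\mathrm{lv}(Z)$ contains $\ell(Z)=\varepsilon+1$. So $Z$ is not alive where $p_0$ has nonempty working part. Therefore **$(Z,0)$ occurs in $p_1(\beta)$ whenever $Z$ is alive at $\beta$.**

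**Lemma 10.** *Suppose $r\in A_{i_\varepsilon,\gamma}$ and $p\le p_1,r$. Then $p$ is compatible with $\pi_k(r)$ for all but finitely many $k<\varepsilon$.*

*Proof.* Only the finitely many $\beta$ at which $p$ has nonempty working part need attention. Fix one, and write $p(\beta)=(s,\mathcal K)$. Fix a solution $u$ and an ordinal $\sigma<f(\beta)$ exceeding all its values. Define
$$Q_k=Y_k\times\nu^*,\qquad S_k=T_k\times\nu^*,$$
$$U_k=\{(\xi,\nu):\nu<\nu^*\text{ and }(D_{\nu^*}(\xi)\cup\{\xi\})\cap T_k\ne\emptyset\}.$$
By (1), $U_k$ is upward closed under $\prec$, and $U_k\cap Q_k=S_k$. By (1) and (5), the sets $U_k$ are pairwise disjoint.

Discard each $k$ for which $U_k$ meets $\mathrm{dom}(s)$. Also discard $k$ if, for some $(Y,\lambda)\in\mathcal K$, the set $Y[\beta]$ meets $T_k$ and no other $T_l$. Only finitely many indices are discarded. For a remaining $k<\varepsilon$, put
$$u'(x)=\begin{cases}u(\pi_k^{-1}x)&\text{if }x\in Q_k,\\ \sigma+u(x)&\text{if }x\in U_k\setminus Q_k,\\ u(x)&\text{otherwise.}\end{cases}$$
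This function is bounded in $f(\beta)$. It solves $\pi_k(r)(\beta)$, whose support lies in $Q_k$. It agrees with $u$ outside $U_k$, so it extends $s$.

Fix $(Y,\lambda)\in\mathcal K$, and put $K=K(Y,\beta)$. Since $U_k$ is upward closed, $u'$ is $\prec$-increasing and at least $\lambda$ on $K\setminus S_k$. So we may assume that $K$ meets $S_k$.

Let $(Y,M)$ be a chart of height $\varepsilon_\beta$. Since $k$ was not discarded, $Y^M$ meets two different sets $T_l$. By (5), $\nu^*\in M\cap\mathrm{lv}(Y)$. Hence $Z$ is alive at $\beta$, and so $u$ is $\prec$-increasing on $K(Z,\beta)$.

Let $x=(\xi,\nu)\in K\cap Q_k$. The position of $\xi$ in $Z$ is $\mathrm{otp}\,D_{\nu^*+1}(\xi)$, which belongs to $M$. The position of $\pi_k^{-1}(\xi)$ is definable from it in $\mathfrak M_{\nu^*+1}$. Therefore
$$x,\ \pi_k^{-1}x\in K(Z,\beta). \tag{6}$$
If moreover $x\in S_k$, put $x^*=(\xi,\nu^*)$. Then $x^*\in K\cap K(Z,\beta)$, and $x^*\prec\pi_k^{-1}x$ by (5). Hence
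$$\lambda\le u(x^*)<u(\pi_k^{-1}x)=u'(x). \tag{7}$$
This verifies the lower bound.

Now let $y\prec x$ be in $K$, with at least one of them in $S_k$. There are three cases.

* *Both lie in $Q_k$.* Then $\pi_k^{-1}y\prec\pi_k^{-1}x$, so $u'(y)<u'(x)$ by (6).
* *$y\in S_k$ and $x\notin Q_k$.* Then $x\in U_k\setminus Q_k$, so $u'(y)<\sigma\le u'(x)$.
* *$x=(\xi,\nu)\in S_k$ and $y=(\eta,\nu')\notin Q_k$.* If $\nu'<\nu^*$, then $\eta\in D_{\nu^*}(\xi)\subseteq Y_k$, which would put $y$ in $Q_k$. So $\nu'\ge\nu^*$. It follows that $y\prec x^*$ and $u'(y)=u(y)$. By (7), $u'(y)<u(x^*)<u'(x)$.

Thus $u'$ is a common solution. ∎

Suppose an extension of $p_1$ forces $\gamma\in\dot X_{i_\varepsilon}$. Extend it below some $r\in A_{i_\varepsilon,\gamma}$. By Lemma 10, extend it further below some $\pi_k(r)\in A_{i_k,\gamma}$ with $k<\varepsilon$. This density argument shows that
$$p_1\Vdash\dot X_{i_\varepsilon}\subseteq\bigcup_{k<\varepsilon}\dot X_{i_k}.$$
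This proves Theorem A(2), and (3) was derived in the introduction. The iteration $\mathbb T*\dot{\mathbb L}*\dot{\mathbb P}$ preserves cardinals and has a dense subset of size $\aleph_3$. Theorem A is proved. ∎

## 6. Proof of Theorem B

Notation in this section is independent of the preceding ones. Besides standard facts on Easton forcing and master conditions [Cu], we use three known results.

**Stationary tower** (Woodin; see [La]). If $\kappa$ is Woodin, the countable stationary tower adds an elementary embedding $k:V\to M$ with $k(\omega_1)=\kappa$, where $M$ is transitive and closed under $\omega$-sequences in the extension.

**Absolute complements** (Woodin; see [St, §4]). Let $j$ witness that $\sigma$ is $\theta$-strong, where $\theta=|V_\theta|$, and let $S$ be a tree on $\omega\times Z$ for some set $Z$. After forcing with $\mathrm{Col}(\omega,2^{2^\sigma})$, there is a tree $S^*$ such that $p[S^*]$ is the complement of $p[j(S)]$ in every further extension by a forcing of size less than $\theta$.

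**Radin forcing** (see [Gi, §5]). Let $i$ witness that $\kappa$ is $2^\kappa$-supercompact, and let $A\subseteq\kappa$ with $\kappa\in i(A)$. Radin forcing with the derived measure sequence of length $\kappa^+$ preserves cardinals and the inaccessibility of $\kappa$. Below a suitable condition it adds a club $C\subseteq A$. If $\alpha<\alpha'$ are consecutive in $C$, then all subsets of $\alpha'$ lie in an extension of the ground model by a forcing of size at most $2^\alpha$.

### 6.1. A criterion for precipitous ideals

**Proposition 11.** *Let $N\models\mathrm{ZFC}$ have a proper class of Woodin cardinals, and let $W$ be a set-generic extension of $N$ satisfying CH. In $W$, let $\lambda=2^{\aleph_1}$ and $\delta=\lambda^+$. Suppose there are infinite $N$-cardinals $\nu<\sigma$ such that:*

(a) *$\sigma$ is strong in $N$, and $\beth_3(\sigma)^N<\delta$;*

(b) *every subset of $\delta$ of size $\aleph_1$ in $W$ is contained in a set in $N$ of $N$-cardinality at most $\nu$.*

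*Then $W$ has a precipitous ideal on $\omega_1$.*

*Proof.* Here $\omega_1$ means $\omega_1^W$. By CH and Hausdorff's construction, $W$ has a $\sigma$-independent family $\langle X_{n,i}:n<\omega,\ i<\lambda\rangle$ of subsets of $\omega_1$. That is, every Boolean combination prescribing membership in countably many of these sets is nonempty.

Say that an ultrafilter $U$ on $\mathcal P(\omega_1)^W$ *codes* $c:\omega\to\lambda$ if it is countably complete for sequences in $W$, and $X_{n,i}\in U\iff c(n)=i$.

**Claim.** *$\mathrm{Col}(\omega,\lambda)$ forces over $W$ that some $U$ codes the generic function and makes $({}^{\omega_1}\delta)^W/U$ well-founded.*

It suffices to verify this for one generic through each given condition. Let $G$ be $W$-generic for the countable stationary tower at a Woodin cardinal above $\delta$, with embedding $k:W\to M$. In $W[G]$, choose a $W$-generic $c:\omega\to\lambda$ extending the given condition.

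Both $c$ and $k{\restriction}\lambda$ belong to $M$ and are countable there. By independence in $M$, there is $z<k(\omega_1)$ such that $z\in k(X_{n,i})\iff c(n)=i$. Then $U_0=\{X:z\in k(X)\}$ codes $c$. Its ultrapower embeds in $M$, so it is well-founded. We must find a suitable ultrafilter inside $W[c]$.

Put $\Sigma=\mathcal P(\nu\times\nu)^N$. In $W[c]$, enumerate $({}^{\omega_1}\nu)^W$ as $\langle h_m:m<\omega\rangle$. For an ultrafilter $U$, let $t_U$ be the tree of finite sequences $\langle(R_n,m_n):n<l\rangle$ from $\Sigma\times\omega$ such that
$$\{\beta:(h_{m_n}(\beta),h_{m_{n+1}}(\beta))\in R_n\}\in U\quad\text{for }n+1<l.$$

Let $F\in N$ be a set of functions from $\nu$ to the ordinals. Call a tree on $\Sigma\times\omega$ *$F$-bad* if it has a branch $\langle(R_n,m_n):n<\omega\rangle$ for which there are $a_n\in F$ with
$$(x,y)\in R_n\ \Rightarrow\ a_{n+1}(y)<a_n(x).$$
If $t_U$ is $F$-bad, the functions $a_n\circ h_{m_n}$ descend modulo $U$. So $t_{U_0}$ is not $F$-bad for any $F$.

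Conversely, let $F_0=({}^\nu\delta)^N$. By (b), every function $\omega_1\to\delta$ in $W$ has the form $a\circ h_m$ with $a\in F_0$. So if $({}^{\omega_1}\delta)^W/U$ is ill-founded, then $t_U$ is $F_0$-bad.

By (a), $W[c]$ contains an $N$-generic $g_0\times g_1$ for $\mathrm{Col}(\omega,\Sigma)\times\mathrm{Col}(\omega,(2^{2^\sigma})^N)$. Take $\theta=|V_\theta|$ above the size of the forcing leading from $N$ to $W[G]$. Take a $\theta$-strongness embedding $j$ of $N$ with critical point $\sigma$, and lift it to the small extension $N[g_0]$.

In $N[g_0]$, trees on $\Sigma\times\omega$ are coded by reals. Let $S$ be the natural tree searching for such a tree, a branch, and the functions $a_n\in F_0$. In every outer model, $p[S]$ is the set of $F_0$-bad trees, $p[j(S)]$ is the set of $j(F_0)$-bad trees, and $p[S]\subseteq p[j(S)]$. Since $j(\nu)=\nu$, the set $j(F_0)\in N$ is again a set of functions from $\nu$ to the ordinals.

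Let $S^*\in N[g_0][g_1]\subseteq W[c]$ be the absolute complement of $j(S)$. In $W[G]$ we have $t_{U_0}\in p[S^*]$.

All relevant parts of $W$ are countable in $W[c]$. So "$U$ codes $c$" is a Borel condition there, and $U\mapsto t_U$ is continuous. The statement "some $U$ codes $c$ and has $t_U\in p[S^*]$" therefore asserts that a certain tree in $W[c]$ is ill-founded. It holds in $W[G]$, hence in $W[c]$. For such a $U$, the tree $t_U$ is not $F_0$-bad. This proves the Claim.

Choose a name $\dot U$ as in the Claim. The map $X\mapsto\|X\in\dot U\|$ is a countably complete homomorphism from $\mathcal P(\omega_1)$ into the completion of $\mathrm{Col}(\omega,\lambda)$. Its range is dense, because $\dot U$ codes the generic. So its kernel $I$ is an ideal, forcing with $\mathcal P(\omega_1)/I$ is equivalent to this collapse, and $\dot U$ is the generic ultrafilter.

A name for a descending sequence in the generic ultrapower would involve at most $\lambda$ functions. Collapsing the union of their ranges would make them functions into $\delta$, contrary to the Claim. So $I$ is precipitous. ∎

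### 6.2. The model

Let $j$ witness that $\kappa$ is huge, and put $N=V_{j(\kappa)}$. Then $V_\kappa$ is an elementary submodel of $N$. So $N$ has proper classes of Woodin and of strong cardinals, and $\kappa$ is a limit of $N$-strong cardinals.

Working in $N$, let $\sigma(\alpha)$ be the least strong cardinal above $\alpha$, and let $t(\alpha)=\beth_3(\sigma(\alpha))$. Let $A$ be the set of inaccessible $\alpha<\kappa$ that are limits of strong cardinals. We force three times.

**First**, let $N_1$ be the extension by the Easton support iteration of $\mathrm{Col}(\alpha,t(\alpha))$ for $\alpha\in A\cup\{\kappa\}$. Each such $\alpha$ remains inaccessible, and $(\alpha^+)^{N_1}>t(\alpha)$.

In $N_1$, $\kappa$ is $2^\kappa$-supercompact by an embedding $i$ with $\kappa\in i(A)$. This is Silver's argument. Since $j(V_\kappa)=N$, the iteration is an initial segment of its image under $j$. The pointwise image of the generic at $\kappa$ gives a master condition. The rest of the image iteration is closed under sequences shorter than the first inaccessible above $t(\kappa)$. So the normal measure on $\mathcal P_\kappa(2^\kappa)$ derived from the lifted embedding already belongs to $N_1$.

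**Second**, let $N_2$ be the Radin extension of $N_1$, with club $C\subseteq A$. Write $\alpha'$ for the successor of $\alpha$ in $C$, and $\alpha^+$ for $(\alpha^+)^{N_1}$.

**Third**, let $N_3$ be the extension of $N_2$ by the Easton product
$$\mathrm{Col}(\omega,{<}\min C)\times\prod_{\alpha\in C}\mathrm{Col}(\alpha^+,{<}\alpha').$$
By the usual factor analysis, $\kappa$ remains inaccessible and the limit points of $C$ are strong limit cardinals. The uncountable cardinals below $\kappa$ are exactly the $\alpha$ and $\alpha^+$ for $\alpha\in C$.

Let $\iota\le\kappa$ be the least inaccessible cardinal of $N_3$. Our model is $V^*=(V_\iota)^{N_3}$. All its uncountable regular cardinals are successors.

A set-generic extension of $V^*$ has the form $(V_\iota)^W$, where $W$ is an extension of $N_3$ by a forcing in $V^*$. Suppose it satisfies CH. Define $\lambda$ and $\delta$ as in Proposition 11. It remains to verify (a) and (b).

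The ordinal $\delta<\iota$ is regular in $N_3$, so it is the successor there of an uncountable cardinal $\mu$. For some $\alpha\in C$, either $(\mu,\delta)=(\alpha,\alpha^+)$ or $(\mu,\delta)=(\alpha^+,\alpha')$.

In both cases $\mu$ is regular with successor $\delta$ in an inner model, namely $N_1$ or $N_3$. So there are $\delta$ pairwise eventually different functions $\mu\to\mu$. If $\mathrm{cf}^W(\mu)\le\omega_1^W$, restricting them to a cofinal set would give $\delta\le\lambda^{\aleph_1}=\lambda$ in $W$. Hence $\mathrm{cf}^W(\mu)>\omega_1^W$.

Let $x\subseteq\delta$ have size $\aleph_1$ in $W$, and take $\gamma\in[\mu,\delta)$ with $x\subseteq\gamma$. For any surjection $b:\mu\to\gamma$ in $W$, there is then $\xi<\mu$ with $x\subseteq b[\xi]$.

*Case 1: $\mu=\alpha$.* Choose $b\in N_1$. By closure, $b[\xi]$ is added by the part of the first iteration below $\alpha$, which has size at most $\alpha$. So it is covered by a set of size $\alpha$ in $N$. Take $\nu=\alpha$ and $\sigma=\sigma(\alpha)$. Then (b) holds, and (a) holds because $t(\alpha)<\delta$.

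*Case 2: $\mu=\alpha^+$.* Take $b$ from the generic for $\mathrm{Col}(\alpha^+,{<}\alpha')$. Then $b[\xi]\in N_2$, and it has size at most $\alpha$ there. By the property of Radin forcing quoted above, it is covered by a set of ordinals in $N_1$ of size at most $(2^\alpha)^{N_1}$. By closure, that set is added by the first iteration up to and including stage $\alpha$. So it is covered by a set in $N$ of size $\nu=(2^{t(\alpha)})^N$. Since $\alpha'$ is an inaccessible limit of strong cardinals in $N$, the cardinal $\sigma=\sigma(\nu)$ satisfies (a).

In each case $\nu$ and $\sigma$ do not depend on $x$. By Proposition 11, $W$ has a precipitous ideal on $\omega_1$, and hence so does $(V_\iota)^W$.

Finally, Strong Condensation for $H(\omega_3)$ implies both CH and that there is no precipitous ideal on $\omega_1$ [Wo]. So it fails in every set-generic extension of $V^*$. ∎

The model $V^*$ has no inaccessible cardinals. We leave open whether a supercompact cardinal together with CH implies that there is a precipitous ideal on $\omega_1$.
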